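\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,top=3cm,bottom=3cm,left=2cm,right=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\ol}{\overline}
\newcommand{\Td}{\widetilde}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

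\begin{document}
\title[Minimal submanifolds of spheres with prescribed metric]
{Minimal submanifolds of spheres with asymptotically prescribed metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Riemannian metric is locally induced by a minimal embedding into a round
sphere of radius $r$, up to an error which is $O(r^\infty)$ with all derivatives.
The same holds globally on simple manifolds whose ray transform is injective on solenoidal
two-tensors. It follows that every simple metric is a smooth limit of metrics of minimal
submanifolds of spheres. We also prove that every finite jet of a metric is realized exactly.
\end{abstract}

\maketitle \tableofcontents

\section{Introduction and statement of the main results}\label{s:intro}

This paper is about the intrinsic geometry of minimal submanifolds of round spheres.
Chern \cite{Ch68} asked which conditions a Riemannian metric must satisfy in order to be
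induced by a minimal immersion into Euclidean space. The same question for spheres has
been studied since the work of Takahashi \cite{Ta66} and Calabi \cite{Ca67}.
By the Gauss equation, an $n$-dimensional minimal submanifold of a sphere of radius $r$
has Ricci curvature at most $(n-1)r^{-2}$. Further curvature inequalities were found by
Chen \cite{Che93}, and much more is known for hypersurfaces, see e.g.\ \cite{CO81}.

These restrictions involve either the radius or the codimension. When both are left free,
the known ways of prescribing the metric rely on symmetry. They apply for instance to compact
isotropy irreducible spaces \cite{Ta66}, to round spheres \cite{dCW71} and to homogeneous
spherical space forms \cite{DZ92}. For a general metric the problem is overdetermined.
Minimal submanifolds of spheres are real analytic, and Bryant \cite{Br85} proved that
no open piece of the hyperbolic plane has an isometric minimal immersion into a sphere,
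whatever its radius and dimension.

The situation in K\"ahler geometry is similar. A general Hodge metric is not induced by
any projective embedding, but by a theorem of Tian \cite{Ti90} (see \cite{Ze98} for
$C^\infty$ convergence) it is a limit of rescaled induced metrics. In the Riemannian case
eigenfunctions give almost isometric embeddings \cite{BBG94,Ze09}, and the heat kernel
embedding can be made exactly isometric \cite{WZ15}. These maps mix different eigenvalues,
so they are in general not minimal. Burago and Ivanov \cite{BI10} realize nearly flat
domains as minimal submanifolds of a function space, but the ambient metric is adapted
to the domain. Minimal surfaces in round spheres which are almost hyperbolic on
average were constructed by Song \cite{So24}, and closed negatively curved ones
by Ancona, Labourie, Roig Sanchis and Toulisse \cite{ALRT25}, in answer to a question of Yau.
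Both constructions use unitary representations of discrete groups.

One is left with the \emph{approximation problem}: is a given Riemannian metric a
$C^\infty$ limit of metrics induced by minimal embeddings into round spheres?
We know of no earlier answer for a general metric, even in a small ball.
We prove that the answer is positive locally for every metric, and globally for every
simple metric. Closed manifolds are not covered by our method.

We now state the results, using the notation of Section~\ref{s:prelim}.
A compact connected Riemannian manifold $(M,g)$ with boundary is \emph{simple} if $\partial M$
is strictly convex and, for each $x\in M$, the map $\exp_x$ is a diffeomorphism from its
domain onto $M$. A simple metric is \emph{s-injective} if every symmetric two-tensor $k$
with $\int k(\dot c,\dot c)\,dt=0$ for all maximal geodesics $c$ is a Lie derivative
$L_Xg$, with $X=0$ on $\partial M$. This holds for simple metrics which are real analytic,
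or generic \cite{SU05}, or nonpositively curved \cite{PS88}, or two-dimensional \cite{PSU13}.
Let $S^N(r)\subset\R^{N+1}$ be the sphere of radius $r$ and $g_E$ the Euclidean metric.

\begin{thm}\label{t:main}
Let $(M,g)$ be a simple s-injective manifold of dimension $n\geq2$. Then there are
$r_0,C>0$ and, for every $r\in(0,r_0)$, a smooth minimal embedding
\[
\Phi_r:M\to S^{N(r)}(r),\qquad N(r)\leq Cr^{1-n},
\]
such that for every $m\in\mathbb N$,
\begin{equation}\label{e:main}
\norm{\Phi_r^*g_E-g}_{C^m(M)}=O(r^m)\quad\text{as }r\to0.
\end{equation}
\end{thm}

The maps $\Phi_r$ are exactly minimal. By Bryant's theorem the error in \eqref{e:main}
cannot in general be removed, even if $g$ is real analytic.

\begin{cor}\label{c:local}
The conclusion of Theorem~\ref{t:main} holds for all sufficiently small closed geodesic balls
around any point of any smooth Riemannian manifold of dimension $n\geq2$. It also holds
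for all closed geodesic balls in a Cartan--Hadamard manifold.
\end{cor}

\begin{cor}\label{c:dense}
Every simple metric is a $C^\infty$ limit of metrics induced by minimal embeddings into
round spheres.
\end{cor}

At a given point the metric can be matched exactly to any finite order.

\begin{thm}\label{t:jets}
Let $g$ be a smooth Riemannian metric near $0\in\R^n$, $n\geq2$, and let $\ell\in\mathbb N$.
For every sufficiently small $r>0$ there is a minimal embedding of a neighborhood of $0$
into a sphere $S^N(r)$ whose induced metric has the same $\ell$-jet at $0$ as $g$.
\end{thm}

Thus, once the radius and the codimension are free, minimality in a sphere imposes no
pointwise condition on the curvature tensor and any finite number of its derivatives.

The flat case shows what the construction should be. The map
$x\mapsto(e^{i\langle x,\xi\rangle/h})_{\xi\in S^{n-1}}$ is a homothetic minimal embedding of
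$\R^n$ into a sphere of $L^2(S^{n-1})$. On a simple manifold we replace the linear phases
by distance functions from exterior points, as in \cite{BI10}; compare also the Poisson
kernel embedding of \cite{BCG95}. We then correct the amplitudes order by order, in the spirit
of \cite{WZ15}, using a theorem of Paternain and Zhou \cite{PZ16}. A smooth spectral cut-off
makes the target finite dimensional. The resulting map is minimal and isometric up to
$O(h^\infty)$, where $r=\sqrt n\,h$.

The main difficulty is to make it exactly minimal. Its Jacobi operator is an indefinite system
of Helmholtz type, of unbounded rank, whose coefficients oscillate at the scale of the
wavelength. Operators of this kind can trap waves even when no geodesic is trapped.
Theorem~\ref{t:gap} shows that this does not happen here. Its proof combines an integral identity
familiar from inverse scattering, a normal operator modelled on that of the ray transform
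\cite{SU04}, an explicit inequality on the sphere (Lemma~\ref{l:symbol}), and a
contradiction argument with defect measures as in \cite{Bu02}.

Section~\ref{s:prelim} collects the facts we use from semi-classical analysis and integral
geometry. The approximate embedding is built in Section~\ref{s:approx} and its Jacobi operator
is estimated in Section~\ref{s:gap}. The results above are proved in Section~\ref{s:embed}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
We identify vectors and covectors by means of $g$, and $\langle\cdot,\cdot\rangle$ is the
complex bilinear pairing of tensors defined by $g$. We write $\Delta=\dv\nabla$ and
$\alpha\odot\beta=\frac12(\alpha\otimes\beta+\beta\otimes\alpha)$. A \emph{tensor} is a symmetric
two-tensor, and it is \emph{solenoidal} if its divergence vanishes. The $L^2$ product and norm
are denoted by $(\,\cdot\,|\,\cdot\,)$ and $\norm{\cdot}$. Real linear operators are extended
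complex linearly.

Most objects depend on a parameter $h>0$ which tends to zero, possibly along a sequence.
\emph{Bounded} means bounded uniformly in $h$, and \emph{tempered} means $O(h^{-m})$ for some $m$.
We write $O(h^\infty)$ for a quantity which is $O(h^m)$ for all $m$.
The space $H^s_h$ is the Sobolev space $H^s$ with each derivative weighted by $h$.

\subsection{Tools from semi-classical analysis}
For $b\in C_0^\infty(T^*\R^n)$ put
\[
\Op(b)u(x)=(2\pi h)^{-n}\iint e^{i(x-y)q/h}\,b(x,q)\,u(y)\,dy\,dq .
\]
We use the basic calculus of \cite[Chapter 4]{Zw12}, that is, $L^2$ boundedness and the
expansions of products and adjoints. It holds with the same proofs for symbols whose values
are bounded operators between Hilbert spaces.

\begin{defn}
A family $u$, tempered in some Sobolev space and supported in a fixed compact set, is
\emph{negligible on} an open set $U\subset T^*\R^n$ if $\norm{\Op(b)u}=O(h^\infty)$ for all
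$b\in C_0^\infty(U)$.
\end{defn}

Differential operators in $h\partial_x$ whose coefficients are bounded in $C^\infty$ preserve
this property. A family which is bounded in $C^\infty$ is negligible on $\{q\neq0\}$.

We also need the elliptic and propagation estimates \cite[Theorems E.33, E.47]{DyZ19} in the
following form. Let $Q$ be a scalar semi-classical differential operator with real principal
symbol $p$, let $\Sigma\subset\R^n$ be compact, and let $b,b'\in C_0^\infty(T^*\R^n)$ with $b'=1$
near $\supp b$. Suppose that every trajectory of the Hamilton field $H_p$ starting in
$\supp b\cap p^{-1}(0)$ stays in the interior of $\{b'=1\}$ until it reaches a point which
does not lie over $\Sigma$. Then for all $u$ supported in $\Sigma$ and all $m$,
\begin{equation}\label{e:prop}
\norm{\Op(b)u}\leq Ch^{-1}\norm{\Op(b')Qu}+C_mh^m\norm{u}.
\end{equation}
If $Q$ depends smoothly on a parameter, the constants are locally uniform in it.

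\subsection{Simple manifolds}
A simple manifold is diffeomorphic to a closed ball, has no conjugate points, and all its
geodesics reach the boundary. Simplicity is an open condition on the metric. In the definition
of s-injectivity one may equivalently use smooth or square integrable tensors \cite{SU04}.

\begin{thm}[Stefanov--Uhlmann \cite{SU05}]\label{t:SU}
The s-injective metrics form an open dense subset of the set of simple metrics on a closed ball,
in the $C^\infty$ topology. This subset contains all real analytic simple metrics.
\end{thm}

We write $\E$ for the average over a unit sphere $S_xM$.

\begin{thm}[{Paternain--Zhou \cite[Theorem 1.2]{PZ16}}]\label{t:PZ}
Let $M$ be simple and s-injective. For every smooth solenoidal tensor $\sigma$ on $M$ there is
$f\in C^\infty(SM)$, constant along the geodesic flow, with
$\E\big(f(x,\xi)\,\xi\otimes\xi\big)=\sigma(x)$ for all $x\in M$.
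\end{thm}

If $\sigma$ ranges over a bounded subset of $C^\infty$, then $f$ can be chosen in a bounded
subset of $C^\infty$. Indeed, bounded subsets of $C^\infty$ are relatively compact, and compact
sets lift to compact sets under a continuous linear surjection of Fr\'echet spaces.

For the rest of the paper $(M,g)$ is as in Theorem~\ref{t:main}. Extend $g$ beyond $\partial M$.
By Theorem~\ref{t:SU}, small closed tubular neighborhoods of $M$ are simple and s-injective.
We fix four of them,
\[
M\subset M_1\subset M_2\subset M_3\subset M_4,
\]
each contained in the interior of the next. We identify $M_4$ with a ball in $\R^n$ and
extend $g$ to $\R^n$, Euclidean near infinity.

Let $\Omega=\Omega_+\sqcup\Omega_-$ be two copies of $\partial M_4$, with Riemannian measure
$d\omega$. For $x\in M_3$ put
\[
S(x,\omega)=\pm\dist(\omega,x)\quad(\omega\in\Omega_\pm),\qquad
\xi_\omega(x)=d_xS(x,\omega).
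\]
The function $S$ is smooth, and $\omega\mapsto\xi_\omega(x)$ maps each of $\Omega_\pm$
diffeomorphically onto $S_xM_3$. Let $\mu(x,\omega)\,d\omega$ be one half of the pull-back of the
uniform probability measure. We also write $\E$ for the integral over $\Omega$ against
$\mu\,d\omega$. In the coordinates $(x,\omega)$ on $SM_3$ the geodesic flow is the flow of
$\nabla S$ with $\omega$ fixed. Liouville's theorem therefore gives
\begin{equation}\label{e:liouville}
\dv(\mu\nabla S)=0.
\end{equation}

\begin{lem}\label{l:morse}
For distinct $x,y\in M_3$, the function $S(x,\cdot)-S(y,\cdot)$ has exactly two critical points
on $\Omega_+$, namely the endpoints of the geodesic through $x$ and $y$. Both are nondegenerate.
\end{lem}

\begin{proof}
The covector $-d_\omega S(x,\omega)$ is the tangential part of the inward unit vector at $\omega$
which points to $x$, and it determines this vector. This gives the critical points.
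At such a point $\dist(\cdot,x)$ and $\dist(\cdot,y)$ have the same gradient. So the Hessian is the
restriction to $T_\omega\partial M_4$ of $\nabla^2\dist(\cdot,x)-\nabla^2\dist(\cdot,y)$.
The kernel of this form contains the direction of the geodesic, which is transversal to
$\partial M_4$. Suppose it also contained a vector $v\neq0$ orthogonal to the geodesic.
The Jacobi fields with value $v$ at $\omega$ which vanish at $x$ and at $y$ respectively would then
have the same derivative at $\omega$. They would coincide, and $x,y$ would be conjugate.
\end{proof}

Our maps take values in the real Hilbert space
\[
\cH=\{u\in L^2(\Omega,\mathbb C):\ u|_{\Omega_-}=\ol{u|_{\Omega_+}}\},\qquad
u\cdot v=\int_\Omega u\,\ol v\,d\omega .
\]
Its complexification is $L^2(\Omega,\mathbb C)$. For a map $\Psi:M_3\to L^2(\Omega,\mathbb C)$ we
write $\Psi_\omega(x)=\Psi(x)(\omega)$.

\subsection{The stress tensor}
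Let $P=-h^2\Delta-1$. The derivative of $P$ with respect to the metric, in the direction of a
tensor $k$, is the operator
\[
B_ku=h^2\Big(\dv(k\nabla u)-\tfrac12\langle d\tr k,du\rangle\Big).
\]
For functions $u,v$ put
\[
T(u,v)=h^2\,du\odot dv-\tfrac12\big(h^2\langle du,dv\rangle-uv\big)g .
\]
Direct differentiation gives
\begin{equation}\label{e:divT}
\dv T(u,v)=-\tfrac12\,(Pu\,dv+Pv\,du).
\end{equation}
If $k$ has compact support, integration by parts gives
\begin{equation}\label{e:green}
\int v\,B_ku=-\int\langle k,T(u,v)\rangle-\tfrac12\int(\tr k)\,v\,Pu .
\end{equation}
For maps $\Phi,\Psi$ into $\cH$ we set $T(\Phi,\Psi)=\int_\Omega T(\Phi_\omega,\ol{\Psi_\omega})\,d\omega$.

\section{The approximate embedding}\label{s:approx}

A \emph{wave} is a map $\Psi=e^{iS/h}a:M_3\to\cH$ whose amplitude has an asymptotic expansion
$a\sim\sum_{j\geq0}h^ja_j$ in $C^\infty(M_3\times\Omega)$. Since $\abs{dS}=1$,
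\begin{equation}\label{e:conj}
\Td P:=e^{-iS/h}Pe^{iS/h}=-ihZ-h^2\Delta,\qquad Za=2\langle dS,da\rangle+(\Delta S)a .
\end{equation}
By \eqref{e:liouville} we have $Z(\sqrt\mu\,u)=2\sqrt\mu\,\langle dS,du\rangle$.
Hence $Z$ has a continuous linear right inverse on $C^\infty(M_3\times\Omega_+)$. It is obtained by
extending the data with compact support in the interior of $M_4$ and integrating along the
geodesics issuing from $\omega$.

Let $f\in C^\infty(SM_3)$ be real and constant along the geodesic flow. On $\Omega_+$ put
$a_0=\sqrt\mu\,f(x,\xi_\omega)$ and solve $Za_{j+1}=i\Delta a_j$ with this right inverse. On
$\Omega_-$ take the complex conjugates. Borel summation gives a wave $\Psi_f$ with
$P\Psi_f=O(h^\infty)$, whose coefficients $a_j$ depend linearly and continuously on $f$.

The phases cancel in the stress tensor of two waves, so this tensor has an expansion in powers
of $h$. If $P$ annihilates both waves up to $O(h^\infty)$, then every coefficient of the
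expansion is solenoidal, by \eqref{e:divT}. The leading coefficient of $T(\Psi_1,\Psi_f)$ is
$\E(f\,\xi\otimes\xi)$, the average being taken over $S_xM_3$.

\begin{thm}\label{t:approx}
For small $h$ there are a subspace $\cH_h\subset\cH$ of dimension $O(h^{1-n})$ and a wave
$F=e^{iS/h}(\sqrt\mu+O(h))$ with values in the unit sphere of $\cH_h$ such that, with all
derivatives,
\begin{equation}\label{e:approx}
PF=O(h^\infty),\qquad nh^2\,dF\cdot dF=g+O(h^\infty).
\end{equation}
\end{thm}

\begin{proof}
We look for a wave $\Phi\sim\Psi_1+\sum_{j\geq1}h^j\Psi_{f_j}$. The leading coefficient of
$T(\Phi,\Phi)$ is $\E(\xi\otimes\xi)=g/n$. The coefficient of $h^j$ is the sum of
$2\E(f_j\,\xi\otimes\xi)$ and of a solenoidal tensor determined by $f_1,\ldots,f_{j-1}$.
By Theorem~\ref{t:PZ} we can choose the $f_j$ successively so that
\begin{equation}\label{e:T}
T(\Phi,\Phi)=g/n+O(h^\infty).
\end{equation}
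Let $e=h^2\abs{d\Phi}^2-\abs{\Phi}^2$. From $P\Phi=O(h^\infty)$ we get
$e=\frac12h^2\Delta\abs{\Phi}^2+O(h^\infty)$. The trace of \eqref{e:T} then reads
\[
\abs{\Phi}^2+\tfrac{2-n}{4}\,h^2\Delta\abs{\Phi}^2=1+O(h^\infty).
\]
Comparing coefficients we find $\abs{\Phi}^2=1+O(h^\infty)$, hence $e=O(h^\infty)$.
Together with \eqref{e:T}, this shows that $\Phi$ satisfies \eqref{e:approx}.

Let $\vartheta\in C_0^\infty((-4,4))$ be real and equal to $1$ on $[-2,2]$. The operator
$\vartheta(-h^2\Delta_\Omega)$ preserves $\cH$, and its range $\cH_h$ has dimension $O(h^{1-n})$
by Weyl's law. It is a semi-classical pseudodifferential operator which is microlocally the
identity near the unit ball bundle of $T^*\Omega$ \cite[Chapter 14]{Zw12}.
As $\abs{d_\omega S}\leq1$, we have $\vartheta(-h^2\Delta_\Omega)\Phi=\Phi+O(h^\infty)$ in
$C^\infty(M_3\times\Omega)$. Let $F$ be this map divided by its norm.
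\end{proof}

We fix such an $F$ and record two of its properties.

\begin{lem}\label{l:control}
Let $m\in\mathbb N$ and let $\sigma$ be a family of real solenoidal tensors, bounded in
$C^\infty(M_3)$. Then there is a family $\Psi:M_3\to\cH$, bounded in the supremum norm, such that
$P\Psi=O(h^m)$ and $T(F,\Psi)=\sigma+O(h^m)$ in the supremum norm.
\end{lem}

\begin{proof}
Write $T(F,\Psi_f)\sim\sum h^iT_i(f)$. Each $T_i$ is a continuous linear map into the solenoidal
tensors, and $T_0(f)=\E(f\,\xi\otimes\xi)$. By Theorem~\ref{t:PZ} and the remark after it, there
are bounded families $f_0,\ldots,f_m$ with $T_0(f_0)=\sigma$ and $\sum_{i+j=l}T_i(f_j)=0$ for
$1\leq l\leq m$. Take $\Psi=\sum_jh^j\Psi_{f_j}$, with each amplitude replaced by its expansion up
to order $h^m$.
\end{proof}

\begin{lem}\label{l:inj}
There is $c>0$ such that $\abs{F(x)-F(y)}\geq c\min(1,\abs{x-y}/h)$ for $x,y\in M$ and small $h$.
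\end{lem}

\begin{proof}
It suffices to consider sequences $h\to0$ along which $x$ and $y$ converge and $z=(x-y)/h$
either converges or tends to infinity. If $z\to0$, the bound follows from Taylor's formula,
\eqref{e:approx} and $h^2\nabla^2F=O(1)$. If $z\to z_0\neq0$, then
$F(x)\cdot F(y)\to\E\cos\xi(z_0)<1$. If $\abs z\to\infty$, write
\[
F(x)\cdot F(y)=\int_\Omega e^{i\abs z\varphi}\sqrt{\mu(x,\omega)\mu(y,\omega)}\,d\omega+O(h),
\qquad \varphi=\frac{S(x,\cdot)-S(y,\cdot)}{\abs{x-y}} .
\]
A subsequence of $\varphi$ converges in $C^\infty(\Omega)$ to a function with finitely many
critical points. This follows from Lemma~\ref{l:morse} if $x$ and $y$ have different limits.
Otherwise the limit is a nonzero linear function of $\xi_\omega$. Integrating by parts outside small
neighborhoods of the critical points, we get $F(x)\cdot F(y)\to0$.
\end{proof}

\section{A polynomial lower bound for the Jacobi operator}\label{s:gap}

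For an immersion $G:M_3\to\cH$ put
\[
\gamma_G=nh^2\,dG\cdot dG,\qquad \cM(G)=-h^2\Delta_{\gamma_G}G-G .
\]
Suppose $\abs G=1$, and let $\Pi_G(x)$ be the orthogonal projection onto the complement of $G(x)$
and of the image of $dG(x)$. Then $-n\cM(G)$ is the trace of the second fundamental form of $G$ in
the unit sphere. Thus
\begin{equation}\label{e:normal}
\Pi_G\cM(G)=\cM(G),
\end{equation}
and $G$ is minimal if and only if $\cM(G)=0$. By Theorem~\ref{t:approx},
$\gamma_F=g+O(h^\infty)$ and $\cM(F)=O(h^\infty)$.

Write $\Pi=\Pi_F$ and call a field $\psi:M_3\to\cH$ \emph{normal} if $\Pi\psi=\psi$. Let $\cD$ be
the linearization of $\cM$ at $F$. The Jacobi operator is $J=\Pi\cD$, acting on normal fields.
This section is devoted to the proof of the following estimate.

\begin{thm}\label{t:gap}
There are $m,h_0>0$ such that $\norm\psi\leq h^{-m}\norm{J\psi}$ for all $h<h_0$ and all smooth
normal fields $\psi$ supported in $M_2$.
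\end{thm}

\subsection{The linearized operator}
We write $\equiv$ for equality modulo differential operators of order at most two with
coefficients $O(h^\infty)$. The variation of $\gamma_F$ in the direction $\psi$ is the tensor
$k(\psi)=nh^2(d\psi\cdot dF+(d\psi\cdot dF)^t)$, and
\begin{equation}\label{e:D}
\cD\psi\equiv P\psi+B_{k(\psi)}F .
\end{equation}
This is an exact identity if $P$ and $B$ are formed with $\gamma_F$. Since $\cM$ commutes with
diffeomorphisms, every vector field $X$ satisfies
\begin{equation}\label{e:gauge}
\cD(dF(X))\equiv0,\qquad k(dF(X))=L_X\gamma_F\equiv L_Xg .
\end{equation}
Define two operators of order zero by
\[
K\psi=-2nh^2\,\psi\cdot\nabla^2F,\qquad V\psi=h\,\psi\cdot dF .
\]
If $\psi$ is normal, then $V\psi=0$ and $k(\psi)=K\psi$. For any tensor $k$ we have
\begin{equation}\label{e:B}
B_kF=-\tfrac1{2n}K^*k+V^*Y,\qquad Y=h\big(\dv k-\tfrac12d\tr k\big).
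\end{equation}
Consequently
\begin{equation}\label{e:J}
J\equiv\Pi\big(P-\tfrac1{2n}K^*K\big)\Pi ,
\end{equation}
again with equality if $\gamma_F$ is used in place of $g$. In particular $J$ is symmetric with
respect to the volume of $\gamma_F$. Differentiating \eqref{e:normal} at $F$ we obtain
\begin{equation}\label{e:DJ}
\cD\psi\equiv J\psi\quad\text{for normal }\psi ,
\end{equation}
with an error of order one.

A tilde indicates that an operator has been rewritten in terms of $\chi=e^{-iS/h}\psi$, as in
\eqref{e:conj}. This removes the oscillation of the coefficients. The operator $\Td P$ has
principal symbol
\[
p(x,q,\omega)=\abs{q+\xi_\omega(x)}^2-1=\abs q^2+2\langle q,\xi_\omega(x)\rangle ,
\]
acting on $L^2(\Omega)$ by multiplication. The operator valued functions $\Td\Pi$, $\Td K$, $\Td V$
are bounded in $C^\infty(M_3)$. Moreover $\Td\Pi=\Pi_0+O(h)$ and $\Td K=K_0+O(h)$. Here $\Pi_0(x)$
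projects onto the functions $\sqrt\mu\,w$ with $\E w=0$ and $\E(w\,\xi)=0$, and
\[
K_0(\sqrt\mu\,w)=2n\,\E(w\,\xi\otimes\xi).
\]

The symbol $p$ is nonnegative for $\abs q\geq2$. In this range it dominates the other term of
\eqref{e:J}.

\begin{lem}\label{l:symbol}
If $\abs q\geq2$, then $\Lambda(x,q):=\Pi_0\big(\frac12p-\frac1{2n}K_0^*K_0\big)\Pi_0\geq0$.
\end{lem}

\begin{proof}
Let $e=q/\abs q$ and $t=\langle e,\xi\rangle$, so that $p=\abs q(\abs q+2t)\geq4(1+t)$.
Let $w$ be orthogonal to all affine functions of $\xi$, and put $\kappa=\E(w\,\xi\otimes\xi)$.
This tensor is trace free, so
\[
\kappa=\alpha\,(e\otimes e-g/n)+2\,e\odot v+\kappa',\qquad
\abs\kappa^2=\tfrac{n-1}n\abs\alpha^2+2\abs v^2+\abs{\kappa'}^2,
\]
where $v\perp e$ and $\kappa'$ is a trace free tensor on $e^\perp$. The function
\[
\phi(\xi)=\alpha\,(t+1)\big(t-\tfrac1n\big)+2\big(t+\tfrac1n\big)\langle v,\xi\rangle+\kappa'(\xi,\xi)
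\]
differs from $\kappa(\xi,\xi)$ by an affine function. Hence $\abs\kappa^2=\E(w\,\ol\phi)$.

The three terms of $\phi$ are orthogonal on each level set of $t$. The averages of
$\abs{\langle v,\xi\rangle}^2$ and $\abs{\kappa'(\xi,\xi)}^2$ over such a level set are
$(1-t^2)\abs v^2/(n-1)$ and $2(1-t^2)^2\abs{\kappa'}^2/(n^2-1)$. Using $\E t^2=1/n$ and
$\E t=\E t^3=0$ we find
\[
\E\,\frac{\abs\phi^2}{4(1+t)}
=\frac{n-1}{4n^2}\abs\alpha^2+\frac{\abs v^2}{n^2}+\frac{\abs{\kappa'}^2}{2n(n+1)}
\leq\frac{\abs\kappa^2}{4n}.
\]
The Cauchy--Schwarz inequality now gives $\abs\kappa^2\leq\frac1{4n}\E(p\abs w^2)$. Therefore
$\frac1{2n}\abs{K_0(\sqrt\mu\,w)}^2=2n\abs\kappa^2\leq\frac12\E(p\abs w^2)$.
\end{proof}

\subsection{Frequencies below two}
Put
\[
\cU=\{(x,q):\ x\in\operatorname{int}M_3,\ \abs q<2\}.
\]
Every covector in $\cU$ is a difference of two unit covectors. We use this to detect a tensor on
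$\cU$ by testing it against pairs of components of $F$. For $\omega,\omega'\in\Omega_+$ let
\[
T_{\omega\omega'}=T(F_\omega,\ol{F_{\omega'}}),\qquad
Ik(\omega,\omega')=\int\langle k,T_{\omega\omega'}\rangle .
\]
Let $W$ be a parametrix of the elliptic operator $X\mapsto\dv L_Xg$, with kernel supported close to
the diagonal, and put $\mathcal Ak=L_{W\dv k}\,g$. The operator $\mathcal A$ has order zero and does
not depend on $h$, and $\dv(1-\mathcal A)$ is smoothing. The principal symbol of $\mathcal A$ at
$\theta$ is the orthogonal projection whose kernel is the space $S^2(\theta^\perp)$ of tensors
on $\theta^\perp$.

\begin{lem}\label{l:born}
Let $k$ be a family of tensors, bounded in $L^2$ and supported in a fixed compact subset of
$\operatorname{int}M_3$. Suppose that $\dv k$ is bounded in $C^\infty$ and that $Ik=O(h^\infty)$ in
$L^2(\Omega_+^2)$. Then $\Op(b)k$ is bounded in $C^\infty$ for every $b\in C_0^\infty(\cU)$.
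\end{lem}

\begin{proof}
Choose $\varepsilon>0$ with $\abs q<2-\varepsilon$ on $\supp b$. Choose $\beta\in C_0^\infty((-4,4))$
with $\beta\geq0$ and $\beta=1$ on $[0,(2-\varepsilon)^2]$. Define
\[
\cN k(x)=h^{1-n}\iint_{\Omega_+^2}\beta\big(\abs{\xi_{\omega'}(x)-\xi_\omega(x)}^2\big)\,
\ol{T_{\omega\omega'}(x)}\,Ik(\omega,\omega')\,d\omega\,d\omega' .
\]
Then $\cN k=O(h^\infty)$ in $C^\infty$. The kernel of $\cN$ is
\begin{equation}\label{e:kernel}
h^{1-n}\iint e^{i\varphi/h}\,c\,d\omega\,d\omega',\qquad
\varphi=\big(S(x,\omega')-S(y,\omega')\big)-\big(S(x,\omega)-S(y,\omega)\big),
\end{equation}
with a matrix amplitude $c=c_0+O(h)$ in $C^\infty$. We claim that $\cN$ is a bounded family in the
usual class $\Psi^{-1}_{1,0}$.

Suppose first that $x$ stays away from $y$. By Lemma~\ref{l:morse}, $\varphi$ has four critical
points in $(\omega,\omega')$, all nondegenerate. At the two with $\omega\neq\omega'$ we have
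$\xi_{\omega'}(x)=-\xi_\omega(x)$, so $c$ vanishes nearby. At the other two $\varphi=0$. Stationary
phase in $2n-2$ variables shows that \eqref{e:kernel} is bounded in $C^\infty$.

For $y$ close to $x$ write $S(x,\omega)-S(y,\omega)=(x-y)\,\Xi_\omega(x,y)$, where $\Xi$ is smooth
and $\Xi_\omega(x,x)=\xi_\omega(x)$. Then $\varphi=(x-y)q$ with $q=\Xi_{\omega'}-\Xi_\omega$.
Introduce polar coordinates around the diagonal of $\Omega_+^2$ and around $q=0$. Since
$\omega\mapsto\Xi_\omega$ is an embedding, $(\omega,\omega')\mapsto(\abs q,q/\abs q)$ is smooth in
these coordinates. For $y=x$ put $u=\frac12(\xi_\omega+\xi_{\omega'})$, so that
\[
u\perp q,\qquad \abs u^2=1-\abs q^2/4 .
\]
The part of the blown-up space where $\abs q<2$ is then parametrized diffeomorphically by
$\abs q\in[0,2)$ and the orthonormal pair $(q/\abs q,u/\abs u)$. So our map is a submersion on
$\supp c$, up to and including the boundary $\abs q=0$. This remains true for $y$ close to $x$.

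In polar coordinates $d\omega\,d\omega'$ is $\abs q^{n-2}$ times a smooth positive density.
Integrating over the fibers, we see that the push-forward of $c\,d\omega\,d\omega'$ has the form
\[
\abs q^{-1}A(x,y,q/\abs q,\abs q)\,dq .
\]
Here $A=A_0+O(h)$ is smooth up to $\abs q=0$ and vanishes for large $\abs q$. With $q=h\theta$, the
kernel \eqref{e:kernel} becomes
\[
\int e^{i(x-y)\theta}\,\abs\theta^{-1}A(x,y,\theta/\abs\theta,h\abs\theta)\,d\theta .
\]
The amplitude is bounded in $S^{-1}_{1,0}$ for $\abs\theta\geq1$. Bounded $\theta$ contribute a kernel
which is bounded in $C^\infty$, because $n\geq2$. This proves the claim.

On the support of the amplitude $h=O(\abs\theta^{-1})$. So the principal symbol of $\cN$ is
$\abs\theta^{-1}A_0(x,x,\theta/\abs\theta,h\abs\theta)$. The leading amplitude of
$T_{\omega\omega'}$ is a positive multiple of
\[
\tau=\xi_\omega\odot\xi_{\omega'}-\tfrac12\big(\langle\xi_\omega,\xi_{\omega'}\rangle-1\big)g
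=u\otimes u+\tfrac14\big(\abs q^2g-q\otimes q\big).
\]
Hence for $0\leq\abs q\leq2-\varepsilon$ the matrix $A_0$ is an integral of $\tau\otimes\tau$, with
positive weight, over the directions of $u$ in $\theta^\perp$. Let $\kappa\in S^2(\theta^\perp)$ be
orthogonal to all these $\tau$. Then $\kappa(u,u)+\frac14\abs q^2\tr\kappa=0$ on a sphere of positive
radius in $\theta^\perp$. Averaging gives $\tr\kappa=0$, and then $\kappa=0$. Thus $A_0$ is
nonnegative, and positive definite on $S^2(\theta^\perp)$.

Let $\mathcal Q=\langle D\rangle\cN+\mathcal A$, where $\langle D\rangle$ is a properly supported
operator on $\operatorname{int}M_3$ with principal symbol $\abs\theta$. This family is bounded in
$\Psi^0_{1,0}$ and uniformly elliptic where $h\abs\theta\leq2-\varepsilon$. By hypothesis
$\mathcal Qk$ is bounded in $C^\infty$. The symbols $b(x,h\theta)$ are bounded in $S^0_{1,0}$ and
supported in the elliptic region. For every $s$, the parametrix construction therefore gives
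$\Op(b)=\mathcal E\mathcal Q+\mathcal R$, with $\mathcal E$ bounded in $\Psi^0_{1,0}$ and $\mathcal R$
bounded in $\Psi^{-s}_{1,0}$. So $\Op(b)k$ is bounded in $H^s$.
\end{proof}

\subsection{Absence of trapped Jacobi fields}
Suppose that Theorem~\ref{t:gap} is false. Then along some sequence $h\to0$ there are smooth normal
fields $\psi$ with
\begin{equation}\label{e:quasi}
\supp\psi\subset M_2,\qquad\norm\psi=1,\qquad\norm{J\psi}=O(h^\infty).
\end{equation}
We fix them until the end of this section, and put $k=K\psi$ and $\chi=e^{-iS/h}\psi$.

Pairing \eqref{e:J} with $\psi$ shows that $\psi$ is bounded in $H^1_h$, and so is $k$. Then
\eqref{e:D}, \eqref{e:DJ} and elliptic regularity show that $\psi$, $\chi$ and $k$ are bounded in
$H^2_h$, and that
\begin{equation}\label{e:eq}
P\psi+B_kF=O(h^\infty)\quad\text{in }L^2 .
\end{equation}

\begin{lem}\label{l:pure}
There is a family of vector fields $X$, tempered in $H^3$ and supported in a fixed compact subset of
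$\operatorname{int}M_3$, such that $k-L_Xg$ is negligible on $\cU$.
\end{lem}

\begin{proof}
Multiply the $\omega$-component of \eqref{e:eq} by $\ol{F_{\omega'}}$ and integrate. By
\eqref{e:green} and \eqref{e:approx} we get $Ik=O(h^\infty)$. Pairing \eqref{e:eq} in the same way
with the maps $\Psi$ of Lemma~\ref{l:control}, we get
\begin{equation}\label{e:sol}
(k\,|\,\sigma)=O(h^\infty)
\end{equation}
for every family of solenoidal tensors $\sigma$ which is bounded in $C^\infty(M_3)$.

Put $X_1=W\dv k$ and $k_1=k-L_{X_1}g=(1-\mathcal A)k$. Then $X_1$ is tempered in $H^3$, $k_1$ is
bounded in $L^2$, and $\dv k_1$ is bounded in $C^\infty$. By \eqref{e:divT} we have
$I(L_{X_1}g)=O(h^\infty)$, so Lemma~\ref{l:born} applies to $k_1$. In particular $k_1$ is negligible
on $\cU\cap\{q\neq0\}$.

Choose $b_0\in C_0^\infty(\cU)$ equal to $1$ near the zero section over a compact set containing the
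supports of $k_1$, and put $k_0=\Op(b_0)k_1$. Then $k_0$ is bounded in $C^\infty$, and $k_1-k_0$ is
negligible on all of $\cU$. Moreover $(k_1-k_0\,|\,\sigma)=O(h^\infty)$ for every family $\sigma$
bounded in $C^\infty$. Since $L_{X_1}g$ is orthogonal to solenoidal tensors, \eqref{e:sol} also holds
for $k_0$.

Solving the Dirichlet problem for $X\mapsto\dv L_Xg$ gives the orthogonal decomposition
\cite[Section 3.3]{Sh94}
\[
k_0=\sigma+L_{X_2}g\ \text{ on }M_3,\qquad\dv\sigma=0,\qquad X_2|_{\partial M_3}=0,
\]
with $\sigma$ and $X_2$ bounded in $C^\infty$. Then $\norm\sigma^2=(k_0\,|\,\sigma)=O(h^\infty)$.
By interpolation $\sigma=O(h^\infty)$ in $C^\infty$.

Near $\partial M_3$ we have $k_0=0$, so $L_{X_2}g=O(h^\infty)$ there. Along a geodesic $c$,
\[
\tfrac d{dt}\langle X_2,\dot c\rangle=\tfrac12(L_{X_2}g)(\dot c,\dot c).
\]
From any point of a thin collar of $\partial M_3$, the geodesics making an angle less than $\pi/4$
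with the outward direction reach $\partial M_3$ without meeting $\supp k_0$. Hence $X_2=O(h^\infty)$
on this collar, with all derivatives by interpolation. Let
$\rho\in C_0^\infty(\operatorname{int}M_3)$ be equal to $1$ outside the collar. Then
$k_0-L_{\rho X_2}g=O(h^\infty)$, and $X=X_1+\rho X_2$ has the required properties.
\end{proof}

\begin{lem}\label{l:negl}
The family $\chi$ is negligible on $\cU$.
\end{lem}

\begin{proof}
Let $X$ be as in Lemma~\ref{l:pure} and put $\chi'=e^{-iS/h}(\psi-dF(X))$. This family is tempered
and supported in a fixed compact set $\Sigma\subset\operatorname{int}M_3$. By \eqref{e:D},
\eqref{e:gauge} and \eqref{e:eq},
\[
\Td P\chi'=-e^{-iS/h}B_{k-L_Xg}F+O(h^\infty).
\]
By \eqref{e:B} and Lemma~\ref{l:pure}, the right side is negligible on $\cU$.

For fixed $\omega$, the trajectories of $H_p$ in $\{p=0\}$ are, up to the parametrization, the curves
$(c,\dot c-\xi_\omega(c))$ with $c$ a unit speed geodesic. Along them $\abs q\leq2$, with equality
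only if $\dot c=-\xi_\omega(c)$. The integral curves of $\nabla S$ are geodesics, so this equality
holds either at all times or at none. Thus a trajectory which starts in $\cU$ stays in $\cU$ until it
reaches $\partial M_3$, and before that it leaves $\Sigma$.

By compactness, for every $b\in C_0^\infty(\cU)$ we can therefore find $b'\in C_0^\infty(\cU)$ such
that \eqref{e:prop} holds for $Q=\Td P$, uniformly in $\omega$. Integrating its square over $\Omega$
shows that $\chi'$ is negligible on $\cU$. The same is then true of $\chi=\Td\Pi\chi'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gap}]
After passing to a subsequence there is a nonnegative measure $\nu$ on $T^*\R^n\times\Omega$ with
\[
(\Op(b)\chi\,|\,\chi)\to\int b\,d\nu,\qquad b\in C_0^\infty(T^*\R^n\times\Omega).
\]
This is the construction of \cite[Theorem 5.2]{Zw12}, with $\omega$ as a parameter. Since $\chi$ is
bounded in $H^2_h$, the measure $\nu$ has mass one and $(\Td P\chi\,|\,\chi)\to\int p\,d\nu$. By
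Lemma~\ref{l:negl} it is supported in $\{x\in M_2,\ \abs q\geq2\}$, where $p\geq0$. From
\eqref{e:J} and \eqref{e:quasi},
\begin{equation}\label{e:energy}
\tfrac1{2n}\norm k^2\to\int p\,d\nu .
\end{equation}

Let $\Td\Lambda=\Td\Pi(\frac12\Td P-\frac1{2n}\Td K^*\Td K)\Td\Pi$, whose principal symbol is
$\Lambda$. Fix $\varepsilon>0$ and $R>2$. By Lemma~\ref{l:symbol} there is
$\zeta\in C_0^\infty(T^*\operatorname{int}M_3)$, with $0\leq\zeta\leq1$, which equals $1$ near
$\{x\in M_2,\ 2\leq\abs q\leq R\}$ and is supported where $\Lambda\geq-\varepsilon/2$.
Lemma~\ref{l:negl} and the $H^2_h$ bound give
\[
\norm{\chi-\Op(\zeta^2)\chi}\leq CR^{-2}+o(1).
\]
The symbol $\zeta^2(\Lambda+\varepsilon)$ is the square of the smooth self-adjoint symbol
$\zeta(\Lambda+\varepsilon)^{1/2}$. It follows that
$(\Td\Lambda\chi\,|\,\chi)\geq-\varepsilon-CR^{-2}-o(1)$. By \eqref{e:energy} the left side tends to
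$-\frac12\int p\,d\nu$. Letting $\varepsilon\to0$ and $R\to\infty$ we conclude that $\int p\,d\nu=0$.
Hence
\begin{equation}\label{e:supp}
\supp\nu\subset\{x\in M_2,\ q=-2\xi_\omega(x)\},\qquad\norm k\to0 .
\end{equation}
As $k$ is bounded in $H^2_h$, the field $Y$ of \eqref{e:B} also tends to zero in $L^2$.

Let $b\in C_0^\infty(T^*\operatorname{int}M_3)$ be real. Put $\Theta=\frac12(\Op(b)+\Op(b)^*)$ on
functions, and let it act componentwise on tensors, where it is symmetric up to $O(h)$. By
\eqref{e:B} and \eqref{e:eq},
\[
(\Td P\chi\,|\,\Theta\chi)=\tfrac1{2n}(k\,|\,\Td K\Theta\chi)-(Y\,|\,\Td V\Theta\chi)+O(h^\infty).
\]
The symbol $b$ is scalar, $\Td K\chi=k$ and $\Td V\chi=0$. So $\Td K\Theta\chi=\Theta k+O(h)$ and
$\Td V\Theta\chi=O(h)$ in $L^2$. Therefore
\[
\operatorname{Im}(\Td P\chi\,|\,\Theta\chi)=O(h)\big(\norm k+\norm Y\big)+O(h^\infty)=o(h),
\]
and
\begin{equation}\label{e:inv}
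\int H_pb\,d\nu=\lim\big(\tfrac ih[\Td P,\Theta]\chi\,\big|\,\chi\big)
=\lim\tfrac2h\operatorname{Im}(\Td P\chi\,|\,\Theta\chi)=0 .
\end{equation}

Now choose $b$ so that, near $\{x\in M_2,\ \abs q=2\}$, the number $b(x,q)$ is the length of the
geodesic from $x$ to $\partial M_3$ in the direction $-q$. This length is smooth because $M_3$ is
simple. On the set $\{q=-2\xi_\omega(x)\}$ the flow of $H_p$ moves $x$ with speed two along the
geodesic tangent to $q$. So $H_pb=2$ on $\supp\nu$, by \eqref{e:supp}. Since $\nu$ has mass one, this
contradicts \eqref{e:inv}.
\end{proof}

\section{The minimal embedding}\label{s:embed}

From now on all fields take values in the finite dimensional space $\cH_h$. The operators $\Pi$ and
$J$ preserve such fields. Let $\mathcal X^s$ be the space of normal fields of class
$H^s(M_1,\cH_h)$. The Sobolev inequalities and elliptic estimates used below hold for Hilbert space
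valued functions, so their constants do not depend on $\dim\cH_h$.

\begin{lem}\label{l:inverse}
For small $h$ there is a linear operator $\mathcal R$ with $J\mathcal R=\mathrm{id}$ on $M_1$, whose
norm $\mathcal X^s\to\mathcal X^{s+2}$ is tempered for every $s\in\mathbb N$.
\end{lem}

\begin{proof}
Given $f\in\mathcal X^s$, extend it to $M_2$ by a fixed linear operator which is bounded on all
Sobolev spaces, and apply $\Pi$. Use the volume of $\gamma_F$, for which $J$ is symmetric. By
Theorem~\ref{t:gap}, the functional $J\varphi\mapsto(\varphi\,|\,f)$ is well defined for smooth
normal $\varphi$ supported in $M_2$, and its norm is at most $Ch^{-m}\norm f$. Let $u$ be the unique
element of the closure of its domain which represents it. Then $u$ depends linearly on $f$, satisfies
$\norm u\leq Ch^{-m}\norm f$, and solves $Ju=f$ in the interior of $M_2$.

Since $u=\Pi u$, the expression $(1-\Pi)\Delta_{\gamma_F}u$ is of first order in $u$. So
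$-h^2\Delta_{\gamma_F}u$ equals $f$ plus a first order expression in $u$, whose coefficients have
tempered derivatives of all orders. Repeated interior estimates for the Laplacian show that
$\mathcal Rf=u|_{M_1}$ has the required bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For a small normal field $\psi$ on $M_1$, the map $F^\psi=(F+\psi)/\sqrt{1+\abs\psi^2}$ is an
immersion into the unit sphere of $\cH_h$. Write
\begin{equation}\label{e:nonlinear}
\Pi\cM(F^\psi)=\cM(F)+J\psi+Q(\psi).
\end{equation}
Fix an integer $s>n/2+1$. The left side is built from derivatives of $F$ and $\psi$ of order at most
two, using inner products, the inverse of a metric close to $g$, and a square root. All derivatives of
$F$ are tempered. Hence there is $a\geq1$, depending on $s$, such that for small $h$ the norm of
$\mathcal R$ is at most $h^{-a}$ and
\[
\norm{Q(\psi)-Q(\psi')}_{H^s}\leq h^{-a}\big(\norm\psi_{H^{s+2}}+\norm{\psi'}_{H^{s+2}}\big)
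\norm{\psi-\psi'}_{H^{s+2}}
\]
whenever $\psi$ and $\psi'$ have norm at most $h^a$ in $\mathcal X^{s+2}$.

Since $\cM(F)=O(h^\infty)$, the map $\psi\mapsto-\mathcal R(\cM(F)+Q(\psi))$ is a contraction of the
ball of radius $h^{3a}$ in $\mathcal X^{s+2}$ for small $h$. Its fixed point $\psi$ is $O(h^\infty)$ in
$H^{s+2}$. It is the limit of the iterates of $0$, which do not depend on $s$. So $\psi=O(h^\infty)$ in
every $C^m(M_1)$.

By \eqref{e:nonlinear} we have $\Pi\cM(F^\psi)=0$. This is a quasilinear elliptic system for $\psi$, so
$\psi$ is smooth on $M$. The projections $\Pi_{F^\psi}$ and $\Pi$ differ by $O(h^\infty)$, so $\Pi$ is
injective on the range of $\Pi_{F^\psi}$. By \eqref{e:normal} it follows that $\cM(F^\psi)=0$. Thus
$F^\psi$ is minimal. It is injective on $M$ by Lemma~\ref{l:inj}, because $F^\psi-F=O(h^\infty)$ in
$C^1$.

Put $r=\sqrt n\,h$ and $\Phi_r=rF^\psi$. Then $\Phi_r^*g_E=\gamma_{F^\psi}=g+O(h^\infty)$, and the
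bound on $N(r)$ comes from Theorem~\ref{t:approx}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{c:local} and \ref{c:dense}]
After rescaling, a small geodesic ball is $C^\infty$ close to the Euclidean unit ball. It is therefore
simple and s-injective, by Theorem~\ref{t:SU}. A geodesic ball in a Cartan--Hadamard manifold is simple,
and it is s-injective by \cite{PS88}. This gives Corollary~\ref{c:local}. For
Corollary~\ref{c:dense}, approximate the given metric by simple s-injective ones, using
Theorem~\ref{t:SU}, and apply Theorem~\ref{t:main} to these.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:jets}]
Let $M$ be a small geodesic ball around $0$. Identify the space of $\ell$-jets of tensors at $0$ with
some $\R^D$, and let $\kappa_t$ be the polynomial tensor with jet $t\in\R^D$. Fix an integer
$s>n/2+\ell+1$. For an integer $L\geq2$, to be chosen, consider the metrics
\[
g_t=g+h^L\kappa_t,\qquad\abs t\leq1 .
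\]

We repeat the construction of Theorem~\ref{t:approx} for $g_t$, keeping the phase $S$ of $g$. The
operator \eqref{e:conj} becomes a formal series $-ihZ+O(h^2)$, whose coefficients are polynomial in $t$.
So the transport equations are solved as before. The stress tensor is solenoidal for $g_t$ up to
$O(h^\infty)$. Hence, at each step, the leading coefficient of its difference from $g_t/n$ is solenoidal
for $g$. This coefficient is a polynomial in $t$. We remove it by applying Theorem~\ref{t:PZ} to each of
its monomials, keeping the earlier choices for the constant one. The parameter $t$ first enters the
amplitude at order $h^{L-1}$.

We obtain maps $F_t$ into the unit sphere of $\cH_h$, smooth in $t$, whose amplitudes differ from that of
$F$ by $O(h^{L-1})$. Uniformly in $t$,
\[
\cM(F_t)=O(h^\infty),\qquad\gamma_{F_t}=g_t+O(h^\infty).
\]
Let $J_t$ be the Jacobi operator of $F_t$. If $L$ is large in terms of $s$ and of the exponent in
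Lemma~\ref{l:inverse}, then $J_t\Pi_{F_t}\mathcal R\,\Pi=\mathrm{id}+O(h)$ on the normal fields of $F_t$
of class $H^s$. A Neumann series gives a tempered right inverse of $J_t$ which is continuous in $t$.

The contraction argument above now yields minimal embeddings $G_t$, continuous in $t$ in the
$C^{\ell+1}$ norm, with $\gamma_{G_t}=g_t+O(h^\infty)$ in $C^\ell$. The $\ell$-jet of $\gamma_{G_t}-g$ at
$0$ is thus $h^L(t+\eta(t))$, where $\eta$ is continuous and $\abs\eta\leq1$ for small $h$. By Brouwer's
theorem there is $t$ with $t=-\eta(t)$. For this $t$ the map $rG_t$, with $r=\sqrt n\,h$, is the required
embedding.
\end{proof}

Finally, we compare these results with Bryant's theorem.

\begin{ex}
Apply Corollary~\ref{c:local} to a disc of radius $R$ in the hyperbolic plane, and rescale by $1/r$. We
obtain embedded minimal discs in unit spheres, of intrinsic radius asymptotic to $R/r$, whose Gauss
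curvature is $-r^2(1+O(r^\infty))$. By Theorem~\ref{t:jets}, for every $\ell$ there are also minimal
surfaces in unit spheres whose curvature agrees with a negative constant to order $\ell$ at a point.
By \cite{Br85}, none of these surfaces has constant curvature on an open set.
\end{ex}

\end{document}
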